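\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage[margin=1.05in]{geometry}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath,amsthm,enumitem,hyperref}

\newcommand{\E}{\mathbf{E}}
\newcommand{\V}{\mathbf{V}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\X}{\mathbf{X}}
\newcommand{\CAT}{\mathsf{CAT}}
\newcommand{\mbar}{\bar m}
\newcommand{\mhat}{\hat m_n}
\newcommand{\mubar}{\bar\mu}
\newcommand{\muhat}{\hat\mu_n}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\para}[1]{\medskip\noindent\emph{#1.}\ }
\setlist[enumerate]{font=\upshape}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

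\begin{document}

\title[Hypercontractivity and Fréchet Means]{Hypercontractivity, Nonlinear Spectral Gaps, and Fréchet Means of Dependent Data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that hypercontractivity, a condition on real-valued test functions, implies a Poincaré inequality for maps into every Hadamard space, with a constant that does not depend on the space. In particular, a reversible Markov kernel with log-Sobolev constant $\lambda$ has nonlinear spectral gap at least a universal multiple of $\lambda^2$ with respect to all Hadamard spaces. The exponent is optimal, and the ordinary spectral gap is known to give no such bound. We deduce finite-sample risk bounds for Fréchet means of dependent observations that assume no relation between the dependence and the metric. For a stationary process with log-Sobolev constant $\lambda$, observed $n$ times at spacing $h$ through an arbitrary Borel map into a Hadamard space, the mean squared error is at most $121(1+1/(\lambda h))/n$ times the Fréchet variance. The parametric rate also holds for nonreversible hypercontractive chains and for general joint laws, including Gibbs measures with a uniform log-Sobolev inequality. The risk bounds extend to $\CAT(\kappa)$ balls of radius below $\pi/(2\sqrt\kappa)$ and to power Fréchet means of heavy-tailed data. The proof alternates optimal lossy descriptions of two random points with geodesic contractions.
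\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

In a linear space, one spectral quantity tells how much a dependent sample is worth. Let $X_1,\dots,X_n$ be the states, at time spacing $h$, of a stationary reversible Markov process with spectral gap $\lambda$. Let $Y_i=g(X_i)$ for a square-integrable map $g$ into a Hilbert space. Summing covariances gives
\begin{equation}\label{eq:intro:hilbert}
 \E\big\|\overline Y_n-\E Y_1\big\|^2\le\Big(1+\frac{2}{\lambda h}\Big)\frac{\E\|Y_1-\E Y_1\|^2}{n}.
\end{equation}
The dependence is examined once, with real test functions, and the conclusion holds for every $g$ in every dimension.

Now let $g$ take values in a Hadamard space $(\Q,d)$, that is, a complete $\CAT(0)$ space. Expectation and sample mean are replaced by the Fréchet means
\[
 \mbar=\operatorname*{arg\,min}_{q\in\Q}\frac1n\sum_{i=1}^n\E\, d(Y_i,q)^2,
 \qquad
 \mhat=\operatorname*{arg\,min}_{q\in\Q}\frac1n\sum_{i=1}^n d(Y_i,q)^2 .
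\]
Rico and Schötz \cite{RS26} bound $\E\,d(\mhat,\mbar)^2$ by the distances that the observations travel under suitable couplings. Their bound for Markov chains requires reversibility and Wasserstein contraction in the metric of $\Q$. It is natural to hope for a condition that, like the one behind \eqref{eq:intro:hilbert}, does not involve $\Q$ or $g$. The spectral gap is not such a condition: a chain with a fixed gap can have risk bounded away from zero after any prescribed number of steps (Proposition~\ref{prp:sharp}).

We show that the log-Sobolev constant is such a condition. With this constant in place of the gap, \eqref{eq:intro:hilbert} holds for Fréchet means in every Hadamard space, up to a universal factor.

\subsection{A Poincaré principle}

For $\theta\in[0,1)$, a pair of random variables $(A,B)$ is \emph{$\theta$-hypercontractive} if
\begin{equation}\label{eq:hyper}
 \E[\varphi(A)\psi(B)]\le\|\varphi(A)\|_{1+\theta}\,\|\psi(B)\|_{1+\theta}
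 \quad\text{for all measurable }\varphi,\psi\ge0 .
\end{equation}
Write $\V[A]=\inf_q\E\,d(A,q)^2$. The main result, Theorem~\ref{thm:main}, states that every such pair with values in a Hadamard space satisfies
\begin{equation}\label{eq:intro:main}
 \V[A]+\V[B]\le\frac{24}{(1-\theta)^2}\,\E\,d(A,B)^2 .
\end{equation}
In a Hilbert space, one linearizes \eqref{eq:hyper} and sums over coordinates, which gives the constant $(1-\theta)^{-1}$. That argument uses only the maximal correlation and so cannot extend. In general Hadamard spaces the exponent $2$ is necessary.

In the proof, two parties hold $A$ and $B$ and take turns describing their points to increasing precision. Each message is optimal for a given price per unit of information. The speaker's variance therefore falls by at least the price of the information sent. The listener has just spoken optimally, so the listener's variance falls by at most about the price of the information leaked. Hypercontractivity says that the total leaked is at most $\theta$ times the total sent.

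In a Hilbert space, one would now subtract the conditional means and turn this imbalance into a lower bound on $\E\,d(A,B)^2$. Subtraction is not available here, and conditional Fréchet means lack the tower property. Instead, we move each point a fixed fraction of the way toward a conditional mean of the \emph{other} point and dilate the metric. Summed over the rounds, this lowers $\E\,d(A,B)^2$ in proportion to the variance removed, and it nearly preserves the optimality of each message.

\subsection{Results}

Let $\V(\mubar)$ be the Fréchet variance of the average marginal law of the observations.

\para{Nonlinear spectral gaps}
Let $(X_0,X_1)$ be one stationary step of a reversible kernel with log-Sobolev constant $\lambda$. For every square-integrable map $g$ into a Hadamard space, Corollary~\ref{cor:gap} gives
\[
 \V[g(X_0)]\le 91\,\lambda^{-2}\,\E\,d\big(g(X_0),g(X_1)\big)^2 .
\]

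\para{Markov chains}
Suppose that a stationary chain, reversible or not, is $\theta$-hypercontractive at some lag $\ell$. Theorem~\ref{thm:markov} gives
\[
 \E\,d(\mhat,\mbar)^2\le\frac{48\,\ell}{(1-\theta)^2}\,\frac{\V(\mubar)}n .
\]
The log-Sobolev form of \eqref{eq:intro:hilbert} follows (Corollary~\ref{cor:lsi}). It applies, for instance, to Langevin diffusions in any dimension, observed through discontinuous maps.

\para{General joint laws}
No Markov structure or common marginal is needed if complementary halves of the sample are hypercontractive, or if the sample has a hypercontractive copy that retains a random fraction of the observations (Theorem~\ref{thm:general}). This gives the rate $n^{-1}$ for Gibbs measures with a uniform log-Sobolev inequality and for all Borel images of well-conditioned Gaussian fields.

\para{Positive curvature and power Fréchet means}
Each of these risk bounds extends to $\CAT(\kappa)$ balls of radius $\varrho<\pi/(2\sqrt\kappa)$ with the factor $\pi^2/\cos^2(\varrho\sqrt\kappa)$ (Theorem~\ref{thm:pos}). Each also yields the rate $n^{-1/2}$ in $L^\alpha$ for power Fréchet means of order $\alpha\in(1,2)$ under $\alpha$-th moments (Theorem~\ref{thm:power}).

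\subsection{Related work}

For independent data, dimension-free risk bounds follow from stability arguments \cite{Sch26} or from a passage to the tangent cone \cite{BBS26}. We use the latter reduction. For dependent data, the closest work is \cite{RS26}. Bulté and Sørensen \cite{BS24} obtain root-$n$ consistency under a contraction condition and an entropy condition. Abuqrais \cite{Abu26} proves central limit theorems for Markov chains on manifolds.

Inequalities such as \eqref{eq:intro:main} are the subject of the theory of nonlinear spectral gaps. The scalar gap controls the nonlinear gap for Hadamard manifolds, for trees, and for spaces whose Izeki--Nayatani invariant is below one \cite{Gro03,IN05,NS11}. Cones over expanders of large girth show that it does not do so in general \cite{Gro03,Kon12}; see also \cite{MN15}. Our sharpness example is this construction. The inequalities known to us that hold uniformly over all Hadamard spaces use additional structure, such as products, couplings, or averaging of a kernel whose nonlinear gap is already known \cite{MN13,EMN19}. In \cite{CE23}, a scalar log-Sobolev inequality upgrades a vector-valued Poincaré inequality that is assumed. Here the nonlinear Poincaré inequality is the conclusion.

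The entropic form of hypercontractivity is due to \cite{AG76,CC09,Nai14}. Lemma~\ref{lmm:info} is a data-processing inequality for interactive protocols, of the kind studied in \cite{LCV17}. The optimal messages are those of Shannon's rate--distortion theory. Iterated conditional means come from Sturm \cite{Stu02}. Random halves were used for real-valued sums by Bradley \cite{Bra92}.

\subsection{Outline}

Notation is fixed in Section~\ref{sec:pre}, and hypercontractivity is discussed in Section~\ref{sec:dep}. Section~\ref{sec:had} proves \eqref{eq:intro:main}, the risk bounds, and their sharpness. Sections~\ref{sec:pos} and~\ref{sec:power} contain the two extensions. Auxiliary lemmas are proved in the appendix.

\section{Setting and notation}\label{sec:pre}

All metric spaces are complete and separable, and $[n]:=\{1,\dots,n\}$. We write $H$, $D$, and $I$ for entropy, relative entropy, and mutual information, with natural logarithms. A \emph{message} is a random variable with finitely many values, possibly defined on an extension of the probability space.

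\para{Means and variances}
For a law $\mu$ with finite second moment, $\V(\mu):=\inf_q\int d(y,q)^2\,\mathrm d\mu(y)$. In a Hadamard space, the infimum is attained at a unique point $m(\mu)$. For random variables $A$ and $T$, we write $\V[A]$ and $m[A]$ for the variance and mean of the law of $A$, and $m[A\mid T]$ for the mean of its conditional law. We set
\[
 \V[A\mid T]:=\E\,d\big(A,m[A\mid T]\big)^2 ,
\]
which is a number. By the triangle inequality, $\sigma[A]:=\V[A]^{1/2}$ satisfies
\begin{equation}\label{eq:lip}
 |\sigma[A]-\sigma[B]|^2\le\E\,d(A,B)^2 .
\end{equation}

\para{Sampling notation}
Let $\X=(X_1,\dots,X_n)$ have coordinates in a Polish space $\mathcal X$. The observations are $Y_i=g(X_i)$ for a Borel map $g\colon\mathcal X\to\Q$. Their average marginal law is $\mubar$, and their empirical measure is $\muhat$. Except in Section~\ref{sec:power}, $\mbar:=m(\mubar)$ and $\mhat:=m(\muhat)$.

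\begin{definition}\label{def:size}
The tuple $\X$ has \emph{effective size} $N>0$ if, for every Hadamard space $\Q$ and every Borel map $g\colon\mathcal X\to\Q$ with $\V(\mubar)<\infty$,
\[
 \E\,d(\mhat,\mbar)^2\le\V(\mubar)/N .
\]
\end{definition}

We do not require $N$ to be maximal.

\section{Dependence through hypercontractivity}\label{sec:dep}

\subsection{Exchanging information}

Condition \eqref{eq:hyper} is symmetric, and it passes from $(A,B)$ to any pair $(g(A),g'(B))$. We use it only through the following lemma.

\begin{lemma}\label{lmm:info}
Let $(A,B)$ be $\theta$-hypercontractive with finitely many values. Put $W_j:=A$ for odd $j$ and $W_j:=B$ for even $j$. Let $Z_1,Z_2,\dots$ be messages, and let $T_j:=(Z_1,\dots,Z_j)$, with $T_0$ constant. Assume that $Z_j$ is conditionally independent of $W_{j+1}$ given $(W_j,T_{j-1})$. Set
\[
 i_j:=I(Z_j;W_j\mid T_{j-1}),\qquad o_j:=I(Z_j;W_{j+1}\mid T_{j-1}).
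\]
Then $\sum_{j\le J}s_jo_j\le\theta\sum_{j\le J}s_ji_j$ whenever $s_1\ge\dots\ge s_J\ge0$.
\end{lemma}

\begin{proof}
Let $P$ be the law of $(A,B)$, and let $P'\ll P$. Let $\varphi^{1+\theta}$ and $\psi^{1+\theta}$ be the densities of the marginals of $P'$ with respect to those of $P$. The Gibbs variational inequality and \eqref{eq:hyper} give
\[
 \frac{D(P'_A\|P_A)+D(P'_B\|P_B)}{1+\theta}
 =\int\log(\varphi\psi)\,\mathrm dP'
 \le D(P'\|P)+\log\int\varphi\psi\,\mathrm dP\le D(P'\|P).
\]
Average this over the conditional laws $P'$ given $T_k$ to get
\[
 I(T_k;A)+I(T_k;B)\le(1+\theta)\,I(T_k;A,B).
\]
By the chain rule, the left-hand side is $\sum_{j\le k}(i_j+o_j)$. By the chain rule and conditional independence, $I(T_k;A,B)=\sum_{j\le k}i_j$. Hence $\sum_{j\le k}(\theta i_j-o_j)\ge0$ for every $k$. Summation by parts completes the proof.
\end{proof}

\subsection{Examples}

\begin{example}[Log-Sobolev inequalities]\label{exa:lsi}
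Consider a stationary reversible Markov process $(\xi_s)_{s\ge0}$ with invariant law $\pi$ and Dirichlet form $\mathcal E$. It has \emph{log-Sobolev constant} $\lambda>0$ if
\[
 \int f^2\log\frac{f^2}{\int f^2\,\mathrm d\pi}\,\mathrm d\pi\le\frac2\lambda\,\mathcal E(f,f)
\]
for all $f$ in the domain of $\mathcal E$. By Gross's theorem \cite{Gro75,DS96,BGL14}, the transition operator at time $s$ is then a contraction from $L^p(\pi)$ to $L^q(\pi)$ for $p>1$ and $q-1=e^{2\lambda s}(p-1)$. With $p=1+e^{-\lambda s}$, Hölder's inequality shows that $(\xi_0,\xi_s)$ is $e^{-\lambda s}$-hypercontractive. For a reversible kernel, we use these terms for the process that makes its steps at rate one.

The Langevin diffusion of a strongly convex potential has a log-Sobolev constant that does not depend on the dimension, and bounded perturbations of the potential preserve this \cite[Chapter~5]{BGL14}.
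\end{example}

\begin{example}[Gibbs measures]\label{exa:gibbs}
The Glauber dynamics of a law on a finite product space resamples each coordinate at rate one from its conditional law given the others. Consider an Ising model with probabilities proportional to $\exp(-x^\top Mx/2)$, where the spectrum of $M$ lies in an interval of length $w<1$. Bauerschmidt and Bodineau \cite{BB19} prove a log-Sobolev inequality for the form $\sum_i\E|\nabla_if|^2$, with a constant depending only on $w$. The conditional probabilities are bounded below in terms of $\max_i\sum_k|M_{ik}|$. So the Glauber dynamics has a log-Sobolev constant depending only on this quantity and $w$.
\end{example}

\begin{example}[Gaussian fields]\label{exa:gauss}
Two jointly Gaussian vectors whose canonical correlations are at most $\theta$ form a $\theta$-hypercontractive pair \cite{Nel73}. Let $\X$ be jointly Gaussian, with a covariance matrix of condition number at most $c$. Let $u$ and $v$ be linear forms of unit variance in disjoint sets of coordinates. The coefficient vectors of $u+v$ and $u-v$ have equal norms, so $\operatorname{Var}(u+v)\le c\operatorname{Var}(u-v)$. Hence disjoint subtuples of $\X$ are $\theta$-hypercontractive with $\theta=(c-1)/(c+1)$.
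\end{example}

\subsection{Relation to other notions of dependence}

Hypercontractivity is preserved by independent products, with the same $\theta$. It therefore does not imply absolute regularity. For example, infinitely many independent Gaussian $\mathsf{AR}(1)$ chains with parameter $\theta\in(0,1)$ form a $\theta$-hypercontractive chain. At every lag, its joint law is singular with respect to the product of its marginals. So our bounds cannot be obtained by replacing distant blocks with independent ones.

Hypercontractivity does not contain the transport sensitivity of \cite{RS26}, which permits observations to share a nonconstant function. Nor does it cover the Rademacher $\mathsf{AR}(1)$ process discussed there. We do not know whether a modified log-Sobolev inequality suffices for our results.

\section{Quadratic Fréchet means in Hadamard spaces}\label{sec:had}

In this section, $(\Q,d)$ is a Hadamard space, and all random points have finite second moments.

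\subsection{Preliminaries}

Let $[y,p]_t$ be the point at fraction $t$ of the geodesic from $y$ to $p$. We use the following facts from \cite[Sections~2, 4 and~6]{Stu03}.
\begin{enumerate}[leftmargin=3em]
\item[(NC)] \textbf{Nonpositive curvature.}
$d([y,p]_t,x)^2\le(1-t)d(y,x)^2+t\,d(p,x)^2-t(1-t)d(y,p)^2$.
\item[(VI)] \textbf{Variance inequality.} If $q$ is a function of $T$, then
\[
 \E\,d(A,q)^2\ge\V[A\mid T]+\E\,d(m[A\mid T],q)^2 .
\]
\item[(CP)] \textbf{Contraction property.} $d(m[A\mid T],m[B\mid T])\le\E[d(A,B)\mid T]$.
\item[(JI)] \textbf{Jensen's inequality.} $F(m[A\mid T])\le\E[F(A)\mid T]$ for convex Lipschitz $F$.
\end{enumerate}
Taking $q=m[A]$ in (VI) gives
\begin{equation}\label{eq:total}
 \V[A]\ge\E\,d(A,M)^2+\V[M]\qquad\text{for }M=m[A\mid T].
\end{equation}
The next lemma describes the operation that replaces subtraction.

\begin{lemma}[Contraction and dilation]\label{lmm:zoom}
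Let $\tau>0$ and $t:=\tau/(1+\tau)$. Put $d':=(1+\tau)d$ and $y^p:=[y,p]_t$. For all $x,y,z,p,q\in\Q$,
\begin{align}
 d'(y^p,z^q)^2&\le d(y,z)^2+\tau^2d(p,q)^2
 +\tau\big(d(y,q)^2-d(y,p)^2+d(z,p)^2-d(z,q)^2\big),\label{eq:zoom1}\\
 d'(y^p,x)^2&\ge(1+\tau)\,d(y,x)^2-\tau\,d(y,p)^2 .\label{eq:zoom2}
\end{align}
In particular, $y\mapsto y^p$ is $1$-Lipschitz from $d$ to $d'$.
\end{lemma}

\begin{proof}
Apply (NC) to $y^p$ with $x=z^q$, and then to $z^q$ with $x=y$ and with $x=p$. Dividing by $(1-t)^2=(1+\tau)^{-2}$ gives \eqref{eq:zoom1}. The triangle inequality gives $d(y,x)\le t\,d(y,p)+(1-t)\,d'(y^p,x)$, and convexity of the square yields \eqref{eq:zoom2}. The last claim is \eqref{eq:zoom1} with $q=p$.
\end{proof}

\begin{lemma}[Optimal messages, proof in Appendix~\ref{app:message}]\label{lmm:message}\leavevmode
\begin{enumerate}[label=(\roman*)]
\item Let $W,W',T$ have finitely many values, let the point $A$ be a function of $(W,T)$, and let $s>0$. There is a message $Z^*$, conditionally independent of $W'$ given $(W,T)$, such that
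\begin{align}
 \V[A\mid T]-\V[A\mid T,Z^*]&\ge s\,I(Z^*;W\mid T),\label{eq:opt1}\\
 \V[A\mid T,Z^*]-\V[A\mid T,Z^*,Z]&\le s\,I(Z;W\mid T,Z^*)
 \quad\text{for every message }Z.\label{eq:opt2}
\end{align}
\item Let $B$ have finitely many values, and let $\varepsilon>0$. There is $s>0$ such that $\V[B]-\V[B\mid Z]\le\varepsilon+s\,I(Z;B)$ for every message $Z$.
\end{enumerate}
\end{lemma}

\subsection{The Poincaré inequality}

\begin{theorem}[Poincaré inequality]\label{thm:main}
Let $\theta\in[0,1)$, and let $(A,B)$ be a $\theta$-hypercontractive pair of $\Q$-valued random variables with finite second moments. Then
\[
 \V[A]+\V[B]\le\gamma_\theta\,\E\,d(A,B)^2,\qquad\gamma_\theta:=\frac{24}{(1-\theta)^2}.
\]
\end{theorem}

\begin{proof}
Map $A$ and $B$ to a nearest point among the first $k$ terms of a dense sequence. This preserves hypercontractivity, and the images converge to $A$ and $B$ in $L^2$. By \eqref{eq:lip}, we may assume that $A$ and $B$ have finitely many values. Let $W_j$ be as in Lemma~\ref{lmm:info}.

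Set $\tau:=(1-\theta)/6$. Since $\tau+(1+\tau)\theta<\theta+2\tau=1-4\tau$, we can fix $K>1$ with
\begin{equation}\label{eq:K}
 \tau+(1+\tau)K\theta\le1-4\tau .
\end{equation}
Fix $\varepsilon>0$, and let $s_0$ be given by Lemma~\ref{lmm:message}\,(ii) for $B$. Round $j\ge1$ uses the price $s_j:=K^{-j}s_0$ and the metric $d_j:=(1+\tau)^{j-1}d$. We write $\V_j$ for variances with respect to $d_j$. Geodesics and means do not depend on $j$.

\para{Step 1: the construction}
Before round $j$, we have the past messages $T_{j-1}$ and two random points. The speaker's point $A_j$ is a function of $(W_j,T_{j-1})$, and the listener's point $B_j$ is a function of $(W_{j+1},T_{j-1})$. Initially, $A_1:=A$ and $B_1:=B$.

Let $Z_j$ be the message of Lemma~\ref{lmm:message}\,(i) for $(W,W',T)=(W_j,W_{j+1},T_{j-1})$, the point $A_j$, the price $s_j$, and the metric $d_j$. Put $T_j:=(T_{j-1},Z_j)$ and
\[
 p_j:=m[B_j\mid T_{j-1}],\qquad q_j:=m[A_j\mid T_j].
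\]
Thus $p_j$ is computed before the message and $q_j$ after it. With the notation of Lemma~\ref{lmm:zoom}, move the points and exchange their roles:
\[
 B_{j+1}:=A_j^{\,p_j},\qquad A_{j+1}:=B_j^{\,q_j}.
\]
These are functions of $(W_{j+2},T_j)$ and $(W_{j+1},T_j)$, respectively, as required. Lemma~\ref{lmm:info} applies to the messages $Z_j$, and we use its notation $i_j,o_j$. We follow the two quantities
\[
 D_j:=\E\,d_j(A_j,B_j)^2,\qquad U_j:=\V_j[A_j\mid T_{j-1}]+\V_j[B_j\mid T_{j-1}].
\]
The claim is $U_1\le\gamma_\theta D_1$.

\para{Step 2: the effect of one round}
Define the nonnegative numbers
\begin{align*}
 e_j&:=\E\,d_j(A_j,p_j)^2-\V_j[A_j\mid T_j],\\
 f_j&:=\E\,d_j(B_j,p_j)^2-\V_j[B_j\mid T_j]=\V_j[B_j\mid T_{j-1}]-\V_j[B_j\mid T_j],\\
 h_j&:=\E\,d_j(B_j,q_j)^2-\V_j[B_j\mid T_j].
\end{align*}
As $p_j$ is a function of $T_{j-1}$, \eqref{eq:opt1} gives
\begin{equation}\label{eq:speaker}
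 e_j\ge\V_j[A_j\mid T_{j-1}]-\V_j[A_j\mid T_j]\ge s_ji_j .
\end{equation}
By (VI), $\E\,d_j(p_j,q_j)^2\le e_j$. Taking expectations in \eqref{eq:zoom1} therefore gives $D_{j+1}\le D_j+\tau^2e_j+\tau(-e_j+f_j-h_j)$, that is,
\begin{equation}\label{eq:energy}
 D_j-D_{j+1}\ge\tau\big((1-\tau)e_j+h_j-f_j\big).
\end{equation}

Let $Z$ be any message. Using \eqref{eq:zoom2} with $x=m[B_{j+1}\mid T_j,Z]$, we obtain
\begin{equation}\label{eq:lower}
 \V_{j+1}[B_{j+1}\mid T_j,Z]\ge(1+\tau)\V_j[A_j\mid T_j,Z]-\tau\big(\V_j[A_j\mid T_j]+e_j\big).
\end{equation}
Take $Z$ constant in \eqref{eq:lower}, and use the Lipschitz property in Lemma~\ref{lmm:zoom} conditionally on $T_j$. This gives the first line below. The same argument for $A_{j+1}$ gives the second:
\begin{align}
 \V_j[A_j\mid T_j]-\tau e_j&\le\V_{j+1}[B_{j+1}\mid T_j]\le\V_j[A_j\mid T_j],\label{eq:varA}\\
 \V_j[B_j\mid T_j]-\tau h_j&\le\V_{j+1}[A_{j+1}\mid T_j]\le\V_j[B_j\mid T_j].\label{eq:varB}
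\end{align}
The two lower bounds and the first inequality in \eqref{eq:speaker} yield
\begin{equation}\label{eq:variance}
 U_j-U_{j+1}\le(1+\tau)e_j+f_j+\tau h_j .
\end{equation}

\para{Step 3: the listener learns little}
Subtract \eqref{eq:lower} from the upper bound in \eqref{eq:varA}, and apply \eqref{eq:opt2}. For every message $Z$,
\begin{align*}
 \V_{j+1}[B_{j+1}\mid T_j]-\V_{j+1}[B_{j+1}\mid T_j,Z]
 &\le\tau e_j+(1+\tau)\big(\V_j[A_j\mid T_j]-\V_j[A_j\mid T_j,Z]\big)\\
 &\le\tau e_j+(1+\tau)\,s_j\,I(Z;W_j\mid T_j).
\end{align*}
Take $Z=Z_{j+1}$. Since $W_j=W_{j+2}$ and $s_j=Ks_{j+1}$, we get
\[
 f_{j+1}\le\tau e_j+(1+\tau)K\,s_{j+1}o_{j+1}.
\]
The choice of $s_0$ gives $f_1\le\varepsilon+Ks_1o_1$. Fix $J\ge2$, and let $e,f,h$ be the sums of $e_j,f_j,h_j$ over $j\le J$. By Lemma~\ref{lmm:info}, \eqref{eq:speaker}, and \eqref{eq:K},
\begin{equation}\label{eq:listener}
 f\le\varepsilon+\tau e+(1+\tau)K\theta\sum_{j\le J}s_ji_j\le\varepsilon+(1-4\tau)e .
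\end{equation}

\para{Step 4: summation}
Sum \eqref{eq:energy} and \eqref{eq:variance} over $j\le J$, and insert \eqref{eq:listener}. As $D_{J+1}\ge0$,
\[
 D_1\ge\tau(3\tau e+h-\varepsilon),\qquad
 U_1-U_{J+1}\le2e+\tau h+\varepsilon\le\frac2{3\tau}(3\tau e+h)+\varepsilon .
\]
Hence
\[
 U_1-U_{J+1}\le\frac{2}{3\tau^2}D_1+\Big(1+\frac2{3\tau}\Big)\varepsilon .
\]
Taking $Z=W_j$ in \eqref{eq:opt2} shows that $\V_j[A_j\mid T_j]\le s_jH(A,B)$. The upper bounds in \eqref{eq:varA} and \eqref{eq:varB} then give
\[
 U_{J+1}\le\V_J[A_J\mid T_J]+\V_J[B_J\mid T_{J-1}]\le(s_J+s_{J-1})H(A,B).
\]
Let $J\to\infty$ and then $\varepsilon\to0$. Since $2/(3\tau^2)=\gamma_\theta$, the proof is complete.
\end{proof}

\begin{corollary}[Nonlinear spectral gap]\label{cor:gap}
Let $(X_k)_{k\ge0}$ be a stationary reversible Markov chain whose kernel has log-Sobolev constant $\lambda$. For every Borel map $g$ into a Hadamard space with $\V[g(X_0)]<\infty$,
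\[
 \V[g(X_0)]\le91\,\lambda^{-2}\,\E\,d\big(g(X_0),g(X_1)\big)^2 .
\]
\end{corollary}

\begin{proof}
We may assume that $X_0$ is not constant. Then $\lambda\le2$, because $\lambda$ is at most the spectral gap. Let $R$ be an independent Poisson variable with mean $1/\lambda$, so that $\E R^2\le3/\lambda^2$. By Example~\ref{exa:lsi}, $(X_0,X_R)$ is $e^{-1}$-hypercontractive. Theorem~\ref{thm:main} and the triangle inequality give
\[
 2\V[g(X_0)]\le\gamma_{1/e}\,\E[R^2]\;\E\,d(g(X_0),g(X_1))^2 ,
\]
and $\gamma_{1/e}<60.1$.
\end{proof}

\subsection{Markov chains}

The completed tangent cone $\mathcal T_o$ at a point $o$ of a $\CAT(\kappa)$ space is a Hadamard space \cite[Theorem~II.3.19]{BH99}. We write $0$ for its apex, $|u|:=d(u,0)$, and $2\ip uz:=|u|^2+|z|^2-d(u,z)^2$. The map $\log_o$ sends $y$ to the initial direction of the geodesic from $o$ to $y$, with length $d(o,y)$. On a Hadamard space, it is $1$-Lipschitz.

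\begin{lemma}[Proof in Appendix~\ref{app:cone}]\label{lmm:cone}
Let $u_1,u_2,\ldots\in\mathcal T_o$. Put $S_0:=0$ and $S_j:=j\cdot m\big(j^{-1}\sum_{i\le j}\delta_{u_i}\big)$.
\begin{enumerate}[label=(\roman*)]
\item The function $\ip u\cdot$ is concave, positively homogeneous, and $|u|$-Lipschitz.
\item Every law $\nu$ on $\mathcal T_o$ with finite second moment satisfies $|m(\nu)|=\sup_{|z|\le1}\int\ip uz\,\mathrm d\nu(u)$. In particular, $|S_j|=\sup_{|z|\le1}\sum_{i\le j}\ip{u_i}z$.
\item $d(S_j,S_{j+1})\le|u_{j+1}|$ and $|S_{j+1}|^2\le|S_j|^2+2\ip{u_{j+1}}{S_j}+|u_{j+1}|^2$.
\item Let $\Q$ be a Hadamard space and $o=m(\mu)$. Then $\int\ip{\log_oy}z\,\mathrm d\mu(y)\le0$ for all $z\in\mathcal T_o$. If $u_i=\log_oy_i$, then the Fréchet mean of $y_1,\dots,y_n$ is within $|S_n|/n$ of $o$.
\end{enumerate}
\end{lemma}

\begin{theorem}[Markov chains]\label{thm:markov}
Let $X_1,\dots,X_n$ be a Markov chain with identical marginal laws. Let $\ell\ge1$ and $\theta\in[0,1)$, and assume that $(X_i,X_{i+\ell})$ is $\theta$-hypercontractive for all $i\le n-\ell$. Then $\X$ has effective size $(1-\theta)^2n/(48\ell)$.
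\end{theorem}

\begin{proof}
Let $u_i:=\log_{\mbar}Y_i$ and $v^2:=\E|u_i|^2=\V(\mubar)$. By Lemma~\ref{lmm:cone}\,(iv), $\E\ip{u_i}z\le0$ for each fixed $z$, and it suffices to show that $\E|S_n|^2\le2\gamma_\theta\ell nv^2$. By Lemma~\ref{lmm:cone}\,(ii), $|S_n|$ is at most the sum of the corresponding quantities for the $\ell$ residue classes of indices modulo $\ell$. By the Cauchy--Schwarz inequality, we may therefore assume $\ell=1$.

Let $A$ be a $\mathcal T_{\mbar}$-valued function of $X_j$, and let $B:=m[A\mid X_{j+1}]$. Theorem~\ref{thm:main} and \eqref{eq:total} give $\V[A]+\V[B]\le\gamma_\theta(\V[A]-\V[B])$. Thus
\begin{equation}\label{eq:contract}
 \sigma\big[m[A\mid X_{j+1}]\big]\le\rho\,\sigma[A],\qquad
 \rho^2:=\frac{\gamma_\theta-1}{\gamma_\theta+1}.
\end{equation}

For a $\mathcal T_{\mbar}$-valued function $F$ of $\X$, average out the coordinates one at a time:
\[
 R_1F:=F,\qquad R_{k+1}F:=m[R_kF\mid X_{k+1},\dots,X_n].
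\]
By (CP), each $R_k$ is a contraction in $L^2$. The conditional law of $X_k$ given $X_{k+1},\dots,X_n$ depends only on $X_{k+1}$. Hence $R_kS_j$ is a function of $X_k,\dots,X_j$ for $k\le j$, and $R_{j+1}S_j=m[R_jS_j\mid X_{j+1}]$. By \eqref{eq:lip}, Lemma~\ref{lmm:cone}\,(iii), and \eqref{eq:contract},
\[
 \sigma[R_{j+1}S_{j+1}]\le\sigma[R_{j+1}S_j]+v\le\rho\,\sigma[R_jS_j]+v .
\]
As $\sigma[S_1]\le v$, it follows that $\sigma[R_jS_j]\le v/(1-\rho)$ and $\sigma[R_{j+1}S_j]\le\rho v/(1-\rho)$.

Each conditioning in the definition of $R_{j+1}$ fixes $u_{j+1}$. Apply (JI) at each step to the convex function $-\ip{u_{j+1}}\cdot$. With the constant point $c:=m[R_{j+1}S_j]$, this gives
\[
 \E\ip{u_{j+1}}{S_j}\le\E\ip{u_{j+1}}{R_{j+1}S_j}
 \le\E\ip{u_{j+1}}c+v\,\sigma[R_{j+1}S_j]\le\frac{\rho v^2}{1-\rho}.
\]
Finally, Lemma~\ref{lmm:cone}\,(iii) yields
\[
 \E|S_n|^2\le\frac{1+\rho}{1-\rho}\,nv^2\le2\,\frac{1+\rho^2}{1-\rho^2}\,nv^2=2\gamma_\theta nv^2 .\qedhere
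\]
\end{proof}

\begin{corollary}\label{cor:lsi}
Let $(\xi_s)$ be a stationary reversible Markov process with log-Sobolev constant $\lambda$. Let $h>0$ and $Y_i=g(\xi_{ih})$ for a Borel map $g$ into a Hadamard space with $\V[Y_1]<\infty$. Then
\[
 \E\,d(\mhat,\mbar)^2\le121\Big(1+\frac1{\lambda h}\Big)\frac{\V[Y_1]}n .
\]
\end{corollary}

\begin{proof}
Apply Theorem~\ref{thm:markov} with $\ell=\lceil1/(\lambda h)\rceil$ and $\theta=e^{-1}$.
\end{proof}

\begin{remark}[Chains that may stay put]
Suppose only that the law of each $(X_i,X_{i+\ell})$ dominates $\epsilon$ times a $\theta$-hypercontractive law with the same marginals. Then Theorem~\ref{thm:main} applies with $\gamma_\theta/\epsilon$, and the effective size is multiplied by $\epsilon$. The case $\theta=0$ includes the refresh chain of \cite{RS26}.
\end{remark}

\subsection{General joint laws}

For $S\subseteq[n]$, write $\X_S:=(X_i)_{i\in S}$.

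\begin{theorem}[General joint laws]\label{thm:general}
Let $\X$ have an arbitrary joint law, and let $\theta\in[0,1)$.
\begin{enumerate}[label=(\alph*)]
\item Let $n\ge2$, and assume that $(\X_S,\X_{[n]\setminus S})$ is $\theta$-hypercontractive whenever $\#S=\lfloor n/2\rfloor$. Then $\X$ has effective size $(1-\theta)^2n/882$.
\item Let $\X'$ have the law of $\X$, and assume that $(\X,\X')$ is $\theta$-hypercontractive. Assume that $\X'_S=\X_S$ for a random set $S$ that contains each index independently with probability $p>0$. Assume also that $S$ is independent of $\X$, and that $S$ is independent of $\X'$. Then $\X$ has effective size $(1-\theta)^2pn/384$.
\end{enumerate}
\end{theorem}

Theorem~\ref{thm:main} will bound the variance of $\mhat$. As Fréchet means can be biased, we also need to pass from the variance to the risk.

\begin{lemma}[From variance to risk]\label{lmm:bias}
Let $a>0$. Assume that $\V[\mhat]\le a^2\V(\mubar)$ for all $\Q$ and $g$ as in Definition~\ref{def:size}. Then $\X$ has effective size $1/(4a^2)$.
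\end{lemma}

\begin{proof}
Let $\zeta$ be a uniformly chosen coordinate of $\X$. For a $\Q$-valued function $A$ of $\zeta$, put $M:=m[A\mid\X]$ and $A':=m[M\mid\zeta]$. The point $M$ is an empirical Fréchet mean, so \eqref{eq:total} and the assumption give $\sigma[A']\le\sigma[M]\le a\,\sigma[A]$. By (VI) given $\zeta$ and by \eqref{eq:lip},
\begin{equation}\label{eq:bias}
 \E\,d(M,A)^2\ge\E\,d(A',A)^2\ge\V[A]-2\sigma[A]\sigma[A'].
\end{equation}

First take $A=m[F\mid\zeta]$, where $F$ is a function of $\X$. By \eqref{eq:total}, (VI) given $\X$, \eqref{eq:bias}, and \eqref{eq:lip},
\begin{align*}
 \V[F]-\V[A]\ge\E\,d(A,F)^2&\ge\E\,d(A,M)^2+\E\,d(M,F)^2\\
 &\ge\V[A]-2\sigma[A]\sigma[A']+\V[F]-2\sigma[F]\sigma[M].
\end{align*}
Hence $\V[A]\le a\,\sigma[A](\sigma[A]+\sigma[F])$. Since $\sigma[A]\le\sigma[F]$, we conclude that
\begin{equation}\label{eq:adjoint}
 \sigma\big[m[F\mid\zeta]\big]\le2a\,\sigma[F].
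\end{equation}

Now take $A=g(\zeta)$, which has law $\mubar$. Then $M=\mhat$, and \eqref{eq:adjoint} with $F=M$ gives $\sigma[A']\le2a^2\sigma[A]$. By (VI) and \eqref{eq:bias},
\[
 \E\,d(\mhat,\mbar)^2\le\V[A]-\E\,d(A,M)^2\le4a^2\V[A].\qedhere
\]
\end{proof}

\begin{lemma}[Subsampling, proof in Appendix~\ref{app:sub}]\label{lmm:sub}
Let $S$ be a uniformly random subset of $[n]$ of size $k\ge1$, independent of $\X$. The Fréchet mean $m_S$ of $(Y_i)_{i\in S}$ satisfies $\E\,d(m_S,\mhat)^2\le\V(\mubar)/k$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:general}]
(a) Fix $S$ of size $k=\lfloor n/2\rfloor$, let $S'$ be its complement, and put $\Delta_S:=\E\,d(m_S,\mhat)^2$. By \eqref{eq:lip}, $\V[\mhat]\le2\V[m_S]+2\Delta_S$, and likewise for $S'$. Average these two bounds and apply Theorem~\ref{thm:main} to $(m_S,m_{S'})$:
\[
 \V[\mhat]\le\gamma_\theta\,\E\,d(m_S,m_{S'})^2+\Delta_S+\Delta_{S'}\le(2\gamma_\theta+1)(\Delta_S+\Delta_{S'}).
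\]
Now average over $S$, using Lemma~\ref{lmm:sub} and $\frac1k+\frac1{n-k}\le\frac9{2n}$. As $2\gamma_\theta+1\le49(1-\theta)^{-2}$, Lemma~\ref{lmm:bias} applies with $4a^2=882(1-\theta)^{-2}/n$.

(b) Let $\mhat'$ be the empirical mean computed from $\X'$. Given $\#S=k\ge1$, the two samples share $m_S$. By Lemma~\ref{lmm:sub}, the conditional expectation of $d(\mhat,\mhat')^2$ is at most $4\V(\mubar)/k$. Given $S=\emptyset$, both means keep their law, so it is at most $4\V[\mhat]\le4\V(\mubar)$, by \eqref{eq:total}. Therefore
\[
 \E\,d(\mhat,\mhat')^2\le8\V(\mubar)\,\E\Big[\frac1{1+\#S}\Big]\le\frac{8\V(\mubar)}{pn}.
\]
By Theorem~\ref{thm:main}, Lemma~\ref{lmm:bias} applies with $a^2=4\gamma_\theta/(pn)$.
\end{proof}

Part (a) applies to the Gaussian fields of Example~\ref{exa:gauss}. Part (b) applies to Example~\ref{exa:gibbs}, as follows.

\begin{corollary}[Gibbs measures]
Let $\mathcal X$ be finite, and assume that the Glauber dynamics of the law of $\X$ has log-Sobolev constant $\lambda$. Then $\X$ has effective size $(1-e^{-\lambda})^2n/1044$.
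\end{corollary}

\begin{proof}
Run the dynamics from $\X$ for unit time to obtain $\X'$, and let $S$ be the set of coordinates that are never resampled. The resampling times are independent of $\X$. Each resampling preserves the law of $\X$, so they are also independent of $\X'$. Apply Theorem~\ref{thm:general}\,(b) with $p=e^{-1}$ and $\theta=e^{-\lambda}$.
\end{proof}

\subsection{Sharpness}

For $\lambda hn\ge1$, the real Ornstein--Uhlenbeck process attains the order of the bound in Corollary~\ref{cor:lsi}. The cones of \cite{Gro03,Kon12} show that the log-Sobolev constant cannot be replaced by the spectral gap, and that the exponents in Theorem~\ref{thm:main} and Corollary~\ref{cor:gap} are optimal.

\begin{proposition}\label{prp:sharp}
There is $c>0$ such that, for arbitrarily large $G$, some two-dimensional Hadamard space carries a stationary reversible chain $(Y_i)$ with finitely many states, $\V[Y_1]=1$, and the following properties.
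\begin{enumerate}[label=(\roman*)]
\item Its nontrivial eigenvalues have modulus at most $3/4$, but $d(\mhat,\mbar)\ge1/2$ almost surely for all $n\le G/6$.
\item It has log-Sobolev constant $c/G$, and $d(Y_1,Y_2)\le2\pi/G$.
\item The associated rate-one process, at times $0$ and $1$, gives an $e^{-c/G}$-hypercontractive pair $(A,B)$ with $\V[A]=\V[B]=1$ and $\E\,d(A,B)^2\le8\pi^2/G^2$.
\end{enumerate}
\end{proposition}

\begin{proof}
By \cite{LPS88}, there are arbitrarily large $6$-regular Cayley graphs $\Gamma$ of girth $G\ge\frac23\log_5\#\Gamma$ whose random walk has nontrivial eigenvalues of modulus at most $\sqrt5/3<3/4$. Give each edge the length $2\pi/G$. The resulting metric graph is $\CAT(1)$, so the Euclidean cone over it is a Hadamard space \cite[Theorem~II.3.14]{BH99}. Let $(Y_i)$ be the stationary random walk on the vertices, placed at distance one from the apex.

The apex is the only point fixed by the group. Hence it equals $\mbar$, and $\V[Y_1]=1$. For $i\le n\le G/6$, the angle between $Y_i$ and $Y_1$ is at most $\pi/3$. Lemma~\ref{lmm:cone}\,(ii) with $z=Y_1$ gives $|\mhat|\ge1/2$, which proves (i).

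The log-Sobolev constant of a reversible chain with uniform invariant law is at least a universal multiple of its gap divided by $\log\#\Gamma$ \cite[Corollary~A.4]{DS96}. This gives (ii). Part (iii) follows from Example~\ref{exa:lsi}, as the number of steps in unit time has second moment $2$.
\end{proof}

\section{Quadratic Fréchet means under a positive curvature bound}\label{sec:pos}

\subsection{Preliminaries}

Let $\kappa>0$, and let $\Q$ be a closed ball with center $o$ and radius $\varrho<\pi/(2\sqrt\kappa)$ in a complete $\CAT(\kappa)$ space. Every law on $\Q$ has a unique Fréchet mean \cite{Yok16}. For $x\in\Q$, define the slope
\[
 s(x):=\sup_{z\in\mathcal T_x,\ |z|\le1}\ \frac1n\sum_{i=1}^n\ip{\log_xY_i}z .
\]
The following deterministic bound is a close relative of the Polyak--Łojasiewicz inequality of \cite{BBS26}.

\begin{lemma}[Proof in Appendix~\ref{app:pos}]\label{lmm:pos}
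For all $x\in\Q$, we have $d(\mhat,x)\le\pi s(x)/\cos(\varrho\sqrt\kappa)$.
\end{lemma}

\subsection{The risk bound}

\begin{theorem}\label{thm:pos}
Let $\X$ have effective size $N$, and let $g\colon\mathcal X\to\Q$ be Borel. Then
\[
 \E\,d(\mhat,\mbar)^2\le\frac{\pi^2}{\cos^2(\varrho\sqrt\kappa)}\,\frac{\V(\mubar)}N .
\]
\end{theorem}

\begin{proof}
By the first variation formula, $\int\ip{\log_{\mbar}y}z\,\mathrm d\mubar(y)\le0$ for all $z\in\mathcal T_{\mbar}$. By Lemma~\ref{lmm:cone}\,(ii), the observations $\log_{\mbar}Y_i$ have population mean $0$ and variance $\V(\mubar)$, and their empirical mean has norm $s(\mbar)$. As $\mathcal T_{\mbar}$ is a Hadamard space, $\E\,s(\mbar)^2\le\V(\mubar)/N$. Now apply Lemma~\ref{lmm:pos}.
\end{proof}

\section{Power Fréchet means in Hadamard spaces}\label{sec:power}

\subsection{Preliminaries}

Let $\Q$ be a Hadamard space, $\alpha\in(1,2)$, and $\omega:=(2-\alpha)/(\alpha-1)$. Assume that $\mubar$ has a finite $\alpha$-th moment. In this section, $\mbar$ and $\mhat$ minimize $q\mapsto\int d(y,q)^\alpha\,\mathrm d\mu(y)$ for $\mu=\mubar$ and $\mu=\muhat$, respectively. The minimizer $m$ for a law $\mu$ is unique and satisfies
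\begin{equation}\label{eq:VIalpha}
 \int\big(d(y,q)^\alpha-d(y,m)^\alpha\big)\,\mathrm d\mu(y)\ge
 \frac{\alpha(\alpha-1)\,d(q,m)^2}{2\big(\int d(y,m)^{\alpha-1}\,\mathrm d\mu(y)+d(q,m)^{\alpha-1}\big)^{\omega}}
\end{equation}
for all $q\ne m$; see \cite{Sch25} and \cite[Section~6.1]{RS26}. Put $\sigma_r:=\int d(y,\mbar)^r\,\mathrm d\mubar(y)$. Constants $c_\alpha$ depend only on $\alpha$.

\subsection{The risk bound}

\begin{theorem}\label{thm:power}
If $\X$ has effective size $N$, then
\[
 \E\big[d(\mhat,\mbar)^\alpha\big]^{1/\alpha}\le
 c_\alpha\,\sigma_{\alpha-1}^{\omega}\Big(\frac{\sigma_{2\alpha-2}}N\Big)^{1/2}
 +c_\alpha\Big(\frac{\sigma_\alpha}N\Big)^{1/\alpha}.
\]
\end{theorem}

\begin{proof}
Let $u(y):=d(y,\mbar)^{\alpha-2}\log_{\mbar}y$, with $u(\mbar):=0$. By the first variation formula, the convex function $t\mapsto d(y,[\mbar,q]_t)^\alpha$ has right derivative $-\alpha\ip{u(y)}{\log_{\mbar}q}$ at $0$. As $\mbar$ is a minimizer, Lemma~\ref{lmm:cone}\,(ii) shows that the image of $\mubar$ under $u$ has quadratic mean $0$. Let $s$ be the norm of the quadratic mean of $u(Y_1),\dots,u(Y_n)$. Then
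\[
 \E s^2\le\sigma_{2\alpha-2}/N,\qquad s\le\hat\sigma:=\frac1n\sum_{i=1}^nd(Y_i,\mbar)^{\alpha-1}.
\]

Put $\delta:=d(\mhat,\mbar)$, and use \eqref{eq:VIalpha} for $\muhat$ at $q=\mbar$. By convexity, its left-hand side is at most $\alpha s\delta$. With the triangle inequality, this gives $\delta\le c_\alpha s(\hat\sigma+2\delta^{\alpha-1})^\omega$. If $\delta^{\alpha-1}>\hat\sigma$, it follows that $\delta\le c_\alpha\hat\sigma\delta^{2-\alpha}$. So in all cases,
\[
 \delta^{\alpha-1}\le c_\alpha\hat\sigma\qquad\text{and hence}\qquad\delta\le c_\alpha s\,\hat\sigma^\omega .
\]
Use the second bound if $\hat\sigma\le2\sigma_{\alpha-1}$, and the first otherwise. With $\beta:=\alpha/(\alpha-1)>2$, we obtain
\[
 \delta^\alpha\le c_\alpha\big(s\,\sigma_{\alpha-1}^\omega\big)^\alpha+c_\alpha|\hat\sigma-\sigma_{\alpha-1}|^\beta .
\]
The linear map $F\mapsto\int F\,\mathrm d(\muhat-\mubar)$ has norm at most $2$ from $L^\infty(\mubar)$ to $L^\infty$. By Definition~\ref{def:size} for the real line, it has norm at most $N^{-1/2}$ from $L^2(\mubar)$ to $L^2$. The Riesz--Thorin theorem, with $F=d(\cdot,\mbar)^{\alpha-1}$, gives $\E|\hat\sigma-\sigma_{\alpha-1}|^\beta\le2^{\beta-2}\sigma_\alpha/N$. Together with $\E s^\alpha\le(\E s^2)^{\alpha/2}$, this proves the claim.
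\end{proof}

\appendix

\section{Auxiliary proofs}

\subsection{Proof of Lemma~\ref{lmm:message}}\label{app:message}

(i) We first show that $\V[A\mid T,Z]+s\,I(Z;W\mid T)$ attains its minimum over messages $Z$. Fix a value $t$ of $T$. For a law $\nu$ on the range of $W$, let $F(\nu)$ be the Fréchet variance of $A$ when $T=t$ and $W\sim\nu$, minus $sH(\nu)$. This is a continuous function on a simplex.

Given $T=t$, the objective equals a constant plus the average of $F$ over the conditional laws of $W$ given $Z$. These laws can be any finite family, with any weights, whose average is the law of $W$ given $T=t$. The convex hull of the graph of $F$ is compact by Carathéodory's theorem, so the minimum is attained.

The objective depends only on the law of $(W,T,Z)$. We may therefore draw a minimizer $Z^*$ conditionally independently of $W'$ given $(W,T)$. Comparison with a constant message gives \eqref{eq:opt1}. Comparison with $(Z^*,Z)$ and the chain rule give \eqref{eq:opt2}.

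(ii) Let $\Delta$ be the diameter of the range of $B$. By (CP), $m[B\mid Z]$ is within $\Delta$ of every point of this range. Let $B'$ be a copy of $B$ that is independent of $Z$. Pinsker's inequality for the laws of $(B,Z)$ and $(B',Z)$ gives
\[
 \V[B]\le\E\,d(B',m[B\mid Z])^2\le\V[B\mid Z]+\Delta^2\sqrt{I(Z;B)/2}.
\]
The last term is at most $\varepsilon+\Delta^4I(Z;B)/(8\varepsilon)$.\qed

\subsection{Proof of Lemma~\ref{lmm:cone}}\label{app:cone}

(i) Homogeneity follows from the definition of the cone metric. For $|u|=1$, we have $-\ip uz=\lim_{r\to\infty}(d(ru,z)-r)$, a limit of convex $1$-Lipschitz functions of $z$.

(ii) The point $b=m(\nu)$ maximizes $2\int\ip uz\,\mathrm d\nu(u)-|z|^2$. Scaling $b$ shows that $\int\ip ub\,\mathrm d\nu(u)=|b|^2$. By (i) and (JI), $\int\ip uz\,\mathrm d\nu(u)\le\ip bz\le|b||z|$ for all $z$.

(iii) Let $G_j(z):=2\sum_{i\le j}\ip{u_i}z-|z|^2$. By the preceding paragraph, (VI), and scaling,
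\[
 G_j(S_j)=|S_j|^2,\qquad G_j(z)\le|S_j|^2-d(z,S_j)^2 .
\]
Put $u:=u_{j+1}$ and $\delta:=d(S_j,S_{j+1})$. As $G_{j+1}=G_j+2\ip u\cdot$, we get
\[
 |S_j|^2+2\ip u{S_j}+\delta^2\le|S_{j+1}|^2\le|S_j|^2-\delta^2+2\ip u{S_j}+2|u|\delta .
\]
The outer terms give $\delta\le|u|$. The second claim follows from $2|u|\delta-\delta^2\le|u|^2$.

(iv) The first variation formula \cite[Corollary~II.3.6]{BH99} says that $t\mapsto d(y,[o,q]_t)^2$ has right derivative $-2\ip{\log_oy}{\log_oq}$ at $0$. By dominated convergence and minimality of $o$, the first claim holds for $z=\log_oq$. Nonnegative multiples of these points are dense in $\mathcal T_o$, so it holds for all $z$.

Let $x$ be the Fréchet mean of $y_1,\dots,y_n$, and put $\delta:=d(x,o)$. By (VI), the Lipschitz property of $\log_o$, and (ii),
\[
 \delta^2\le\frac1n\sum_i\big(d(y_i,o)^2-d(y_i,x)^2\big)
 \le\frac2n\sum_i\ip{u_i}{\log_ox}-\delta^2\le\frac2n|S_n|\delta-\delta^2 .
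\]
Hence $\delta\le|S_n|/n$.\qed

\subsection{Proof of Lemma~\ref{lmm:sub}}\label{app:sub}

Condition on $\X$, and put $u_i:=\log_{\mhat}Y_i$. The function $\Psi(c):=\sup_{|z|\le1}\sum_ic_i\ip{u_i}z$ is convex and nonnegative. By Lemma~\ref{lmm:cone}\,(ii) and (iv), $d(m_S,\mhat)\le\Psi(\mathbf 1_S)/k$.

Let $C$ be the vector of counts in $k$ independent uniform draws from $[n]$. By Lemma~\ref{lmm:cone}\,(iv) and independence, the cross terms in Lemma~\ref{lmm:cone}\,(iii) have nonpositive expectation. Hence $\E\,\Psi(C)^2\le k\V(\muhat)$.

We now use Hoeffding's comparison of sampling with and without replacement \cite{Hoe63}. Realize $S$ by completing the set of drawn indices uniformly at random to a set of size $k$. By symmetry, $\E[C\mid S]=\mathbf 1_S$, so $\E\,\Psi(\mathbf 1_S)^2\le\E\,\Psi(C)^2$. Finally, average over $\X$ and use $\E\,\V(\muhat)\le\V(\mubar)$.\qed

\subsection{Proof of Lemma~\ref{lmm:pos}}\label{app:pos}

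Rescale so that $\kappa=1$. For $x,y,z\in\Q$, the comparison of angles gives
\[
 \cos d(y,z)-\cos d(x,y)\cos d(x,z)\le\sin d(x,y)\,\sin d(x,z)\cos\angle_x(y,z);
\]
see \cite[Section~2.3]{BBS26}. Let $c(r):=r/\sin r$, which is increasing and at least $1$ on $[0,\pi)$. Put $r_i:=d(x,Y_i)$. Take $y=Y_i$, multiply by $c(r_i)$, and average:
\begin{equation}\label{eq:cos}
 \frac1n\sum_ic(r_i)\big(\cos d(Y_i,z)-\cos r_i\cos d(x,z)\big)\le s(x)\sin d(x,z).
\end{equation}
Let $k(x):=n^{-1}\sum_ic(r_i)\cos r_i$. With $z=o$, \eqref{eq:cos} gives $k(x)\cos d(x,o)\ge\cos\varrho-s(x)$. The first variation formula gives $s(\mhat)=0$, so $k(\mhat)\ge\cos\varrho$.

Put $\delta:=d(x,\mhat)<\pi$. If $s(x)>\cos\varrho$, the claim is immediate. Otherwise, $k(x)\ge0$. Let $\hat r_i:=d(\mhat,Y_i)$, and add \eqref{eq:cos} for the pairs $(x,\mhat)$ and $(\mhat,x)$:
\[
 \frac1n\sum_i\big(c(r_i)-c(\hat r_i)\big)(\cos\hat r_i-\cos r_i)+(1-\cos\delta)\big(k(x)+k(\mhat)\big)\le s(x)\sin\delta .
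\]
Every term of the sum is nonnegative. Hence $\delta\le2\tan(\delta/2)\le2s(x)/\cos\varrho$.\qed

\end{document}
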